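# The Complexity of Two-Player Repeated Games with Discounting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Littman and Stone gave a polynomial algorithm for finding an equilibrium of a two-player infinitely repeated game with limit-average payoffs. The known hardness results for patient players need a third player. We show that under discounting two players are enough.

(1) For every fixed discount factor $\delta\in(0,1)$, finding an equilibrium of a two-player repeated game is PPAD-complete, even with payoffs in $\{-2,\dots,2\}$. With $N$ actions, the problem remains PPAD-complete for $1-\delta$ as small as $2^{-0.99N}$, and it is in P once $1-\delta\le 2^{-KN\log N}$ for a constant $K$. Thus the Folk Theorem yields an algorithm only for exponentially patient players.

(2) An $\epsilon$-equilibrium can be found in polynomial time for $\epsilon=\tilde O((1-\delta)^{3/2})$, and finding one is PPAD-hard for $\epsilon=(1-\delta)^2/\mathrm{poly}$. When mixed actions are observable, the exponent $2$ is tight.

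## 1 Introduction

This paper concerns infinitely repeated games in which two players move simultaneously and discount the future. Consider two suppliers who submit sealed bids every week. Predicting a single week is a PPAD-complete problem. Over many weeks, however, each supplier can punish the other, and the Folk Theorem suggests that an equilibrium is easy to build: agree on a course of play and back it with threats.

The computational content of this suggestion has been studied for two decades. Littman and Stone [9] confirmed it for two players with limit-average payoffs. Borgs et al. [2] refuted it for three players. Roth et al. [12] showed that alternating moves admit an FPTAS for any number of players. Velner [13] proved that exact equilibria of alternating move games are computationally equivalent to mean-payoff games, and took this as evidence that, for two players, simultaneous moves are the easier model.

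Mean-payoff games and deterministic discounted games have since been solved in polynomial time, by methods based on a search procedure of OpenAI; see [6,10]. With the usual punishment construction [3,13], this puts alternating move games in P, with or without discounting.

What remains is the textbook model: two players, simultaneous moves, and a given discount factor $\delta$. It is clearly hard when $\delta$ is close to $0$. To our knowledge, no hardness result was known for a discount factor such as $0.99$. Our results are the following.

- We show that finding an equilibrium is PPAD-complete for every $\delta$. For small integer payoffs, we determine the patience at which the problem becomes polynomial, up to a logarithmic factor in the exponent.
- The classical argument gives an $O(1-\delta)$-equilibrium. We give a polynomial algorithm for an $\tilde O((1-\delta)^{3/2})$-equilibrium, and we show that the exponent cannot exceed $2$ unless PPAD has randomized polynomial algorithms. We close this gap only when mixed actions are observable.

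Hence, under discounting, the comparison suggested in [13] is reversed. Alternating moves are tractable for every number of players, and simultaneous moves are hard already for two.

The plan of building a game in which repetition has almost nothing to offer is due to Borgs et al., who use a third player for it. Zero-sum gadgets that fix the probabilities of groups of actions are standard [4]. Our new step is to give the hard part of the game a small probability $\kappa$. Incentives in that part are then of order $\kappa$, while the gains from cooperation are of order $\kappa^2$. Our algorithm uses three classical tools: promised utilities [1], compensation for unobservable randomization [8], and statistical review [11].

Section 2 contains definitions and known results. Section 3 treats exact equilibria and Section 4 treats approximate ones. Two longer proofs appear in the appendix.

## 2 Definitions

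### 2.1 Discounted repeated games

**Actions, plays and utilities.** A *stage game* gives each of two players $N$ actions and rational payoffs $u_1,u_2$, extended bilinearly to mixed actions. In every round $t=0,1,\dots$ the players act simultaneously, and then both see the pair $a^t$ that was played. Throughout, $\eta=1-\delta$. The utility of player $i$ is $\mathbb E\sum_t\eta\delta^tu_i(a^t)$. The input consists of the stage game and a rational $\delta$, and $L$ is its length.

**Strategies and equilibria.** A *strategy* maps each history to a mixed action. A profile is an *$\epsilon$-equilibrium* if no player can gain more than $\epsilon$ by changing his strategy, and an *equilibrium* if this holds with $\epsilon=0$. An algorithm *finds* a profile if it outputs a program that computes the two rational mixed actions after any history, in time polynomial in $L$ and the length of the history. Finite automata are a special case.

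**Threat points.** Let $b_1(q)=\max_a u_1(a,q)$ and $v_1=\min_q b_1(q)$, and define $b_2(p)$ and $v_2$ symmetrically. Linear programming gives *safe* mixed actions $\hat p,\hat q$, which guarantee $v_1,v_2$ to their users. It also gives *punishing* mixed actions $p^\circ,q^\circ$, with $b_1(q^\circ)=v_1$ and $b_2(p^\circ)=v_2$. A game is *normalized* if payoffs in $[0,1]$ have been shifted so that $v_1=v_2=0$.

### 2.2 One-shot games and classical results

**Approximate equilibria.** A pair of mixed actions is a *$\gamma$-equilibrium* of a one-shot game if each is within $\gamma$ of a best response. It is *$\gamma$-well-supported* if every action used with positive probability is within $\gamma$ of a best response.

**Theorem 1 ([4,5]).** *Finding an equilibrium of a bimatrix game is in PPAD. There is a constant $c$ such that finding an $n^{-c}$-equilibrium of an $n\times n$ game with payoffs in $\{0,1\}$ is PPAD-hard.*

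We shift these payoffs to $\{-1,0\}$. Repeating a one-shot equilibrium forever is an equilibrium of the repeated game, so the repeated problem reduces to the one-shot problem.

**The Folk Theorem.** We need the following quantitative form of the construction in [8,9].

**Lemma 1.** *If some distribution over action pairs gives both players at least $4\eta$ in a normalized game, then an equilibrium can be found in polynomial time.*

*Proof.* We may assume that the distribution has weights $1-\theta^*$ and $\theta^*$ on two pairs, numbered $0$ and $1$. Note that $\eta\le1/4$. Moving $\theta^*$ into $[\eta,\delta]$ costs each player at most $\eta$.

Put $\theta_0=\theta^*$. In round $t$, play pair $k_t=1$ if $\theta_t\ge\theta^*$ and pair $k_t=0$ otherwise, and set $\theta_{t+1}=(\theta_t-\eta k_t)/\delta$. By induction, $\theta_t\in[0,1]$ and $|\theta_t-\theta^*|\le\eta/\delta\le2\eta$. The number $\theta_t$ is the discounted share of pair $1$ from round $t$ on, so every continuation utility is at least $\eta$. A deviation followed by permanent punishment yields at most $\eta$. ∎

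## 3 Two-Player Discounted Repeated Games are Inter-Reducible with One-Shot Games

Define the *surplus* of a stage game by
$$S=\max_a\,(u_1(a)+u_2(a))-v_1-v_2 .$$
It bounds the rewards that the future can offer.

**Lemma 2.** *In every equilibrium of the repeated game, the mixed actions $(p,q)$ of the first round are $(S/\eta)$-well-supported in the stage game.*

*Proof.* After an action pair of positive probability, the continuation utility of player 2 is at least $v_2$, since he could switch to $\hat q$. The continuation utility of player 1 is therefore at most $v_1+S$.

Thus playing $a\in\operatorname{supp}p$ and then following the strategy yields at most $\eta u_1(a,q)+\delta(v_1+S)$. Playing any $a'$ and then $\hat p$ yields at least $\eta u_1(a',q)+\delta v_1$. The second plan cannot be better than the first, so $u_1(a',q)-u_1(a,q)\le S/\eta$. The argument for player 2 is symmetric. ∎

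We therefore need a game whose well-supported equilibria are hard to find at a precision much coarser than its surplus.

Let $(A,B)$ be an $n\times n$ game with payoffs in $\{-1,0\}$, and let $m\ge4$. Let $Z$ be the $m\times m$ matrix with $Z_{k,k}=1$, $Z_{k,k+1}=-2$, and zeros elsewhere. The *ladder game* is obtained from the zero-sum game $(Z,-Z)$ in two steps.

1. Replace row $1$ by $n$ copies and column $m$ by $n$ copies.
2. In the $n\times n$ block where these copies meet, replace the zero payoffs by $(A,B)$.

The game has $N=n+m-1$ actions per player and payoffs in $\{-2,\dots,2\}$, and $u_1+u_2\le0$ everywhere. We write $P_k$ and $Q_k$ for the total probability of row $k$ and column $k$, copies included. Put
$$D=\sum_{k=1}^m(2^k-1)=2^{m+1}-m-2 .$$
Then $D\ge2^m\ge16$.

**Lemma 3.** *In the ladder game, $v_1\ge\frac1{D+1}$ and $v_2\ge-\frac1{D-1}$. Hence $S\le\frac2{D^2-1}$. Moreover, player 1 can guarantee $\frac1{D+1}$ with $P_m\ge\frac12$.*

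*Proof.* Let player 1 use $P_k=\frac{2^k-1}{D+1}$ for $k<m$ and $P_m=\frac{2^m}{D+1}\ge\frac12$. His payoff is:

- $P_1=\frac1{D+1}$ against column $1$;
- $P_k-2P_{k-1}=\frac1{D+1}$ against column $k$, for $1<k<m$;
- at least $P_m-2P_{m-1}-P_1=\frac1{D+1}$ against a copy of column $m$.

Let player 2 use $Q_1=\frac{2^m-2}{D-1}$ and $Q_k=\frac{2^{m-k+1}-1}{D-1}$ for $k>1$. His payoff is:

- $-Q_m=-\frac1{D-1}$ against row $m$;
- $2Q_{k+1}-Q_k=-\frac1{D-1}$ against row $k$, for $1<k<m$;
- at least $2Q_2-Q_1-Q_m=-\frac1{D-1}$ against a copy of row $1$. ∎

The next lemma shows that a precision of order $1/D$ already forces the players to solve $(A,B)$.

**Lemma 4.** *Let $(p,q)$ be $\omega$-well-supported in the ladder game, with $\omega\le\frac1{8D}$. Then $P_1,Q_m\ge\frac1{2D}$, and the conditional distributions $x,y$ on the copies are $2D\omega$-well-supported in $(A,B)$.*

*Proof.* Write $b_1=b_1(q)$ and $b_2=b_2(p)$. We have $b_i\ge v_i$ and
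$$b_1+b_2\le u_1(p,q)+u_2(p,q)+2\omega\le\tfrac1{4D}.$$
Column $1$ pays player 2 exactly $-P_1$. Hence
$$P_1\ge-b_2\ge b_1-\tfrac1{4D}\ge\tfrac1{D+1}-\tfrac1{4D}\ge\tfrac1{2D}.$$

Row $m$ pays player 1 exactly $Q_m$, and no row pays more than $b_1$. The mixed action of Lemma 3 therefore earns at most $(Q_m+b_1)/2$ against $q$, and it earns at least $\frac1{D+1}$. Since $b_1\le\frac1{4D}-b_2\le\frac1{4D}+\frac1{D-1}$ and $D\ge16$, we get
$$Q_m\ge\tfrac2{D+1}-\tfrac1{D-1}-\tfrac1{4D}\ge\tfrac1{2D}.$$

Finally, the payoffs of copies $i$ and $i'$ of row $1$ differ by $Q_m((Ay)_i-(Ay)_{i'})$. So every $i\in\operatorname{supp}x$ is within $\omega/Q_m\le2D\omega$ of a best response to $y$. The same holds for the columns. ∎

In the opposite direction, the case analysis of Littman and Stone applies once $\eta$ is small enough.

**Lemma 5.** *There is a constant $K$ such that, for payoffs in $\{-2,\dots,2\}$ and $\eta\le2^{-KN\log N}$, an equilibrium can be found in polynomial time.*

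*Proof.* Normalize the game, and let $\mu\ge0$ be the maximum of $\min(u_1,u_2)$ over the convex hull of the payoff vectors. It is attained at a vertex, or where an edge crosses the diagonal. By Cramer's rule, the original threat points have denominators $2^{O(N\log N)}$. So if $\mu>0$, then $\mu\ge2^{-O(N\log N)}$ and Lemma 1 applies.

If $\mu=0$, the minimax theorem gives nonnegative weights, not both zero, with $\lambda_1u_1+\lambda_2u_2\le0$ everywhere. If both weights are positive, then $(\hat p,\hat q)$ is a one-shot equilibrium, since against a safe action no player can exceed $0$. If, say, $\lambda_1=0$, then $u_2\le0$ everywhere. In that case $\hat q$ and a best response to it form a one-shot equilibrium. ∎

Combining the lemmas gives our main result.

**Theorem 2.** *Consider finding an equilibrium of a two-player repeated game with $N$ actions and payoffs in $\{-2,\dots,2\}$.*

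1. *For every fixed rational $\delta\in(0,1)$, the problem is PPAD-complete.*
2. *It remains PPAD-complete for every polynomial-time computable choice of $\delta=\delta(N)$ with $1-\delta\ge2^{-0.99N}$.*
3. *It is in P when $1-\delta\le2^{-KN\log N}$.*

*Proof.* Item 3 is Lemma 5, and membership in PPAD was noted after Theorem 1.

For hardness, let $(A,B)$ and $\gamma=n^{-c}\le1/4$ be as in Theorem 1. Choose $m\ge4$ with $2^m\ge5/(\eta\gamma)$. By Lemmas 2 and 3, the first round of any equilibrium of the repeated ladder game is $\omega$-well-supported, where $\omega=\frac2{(D^2-1)\eta}$. We have
$$2D\omega\le\frac5{D\eta}\le\gamma\le\frac14 .$$
Lemma 4 thus extracts a $\gamma$-equilibrium of $(A,B)$.

For item 1, $m=O(\log n)$ suffices. For item 2, take $N=200n$. Then $m=199n+1$ and $1/\eta\le2^{198n}$, so the condition on $m$ holds for large $n$. ∎

The reduction reads only the first round, so it applies to any representation of strategies from which that round can be computed. It also applies to subgame perfect equilibria, which are in particular equilibria. Finally, Lemma 2 holds for a game repeated $H$ times, with $H$ in place of $1/\eta$. So the hardness extends to every finite horizon up to $2^{0.99N}$.

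## 4 Complexity of Computing an Approximate Equilibrium

In this section payoffs lie in $[0,1]$, unless stated otherwise. Our results are collected in the following theorem.

**Theorem 3.**

1. *There is a constant $c'$ such that finding an $(\eta^2/L^{c'})$-equilibrium is PPAD-hard under randomized reductions. This holds for every fixed $\delta$, and whenever $1/\eta$ is polynomially bounded. If strategies must be given as finite automata, the reduction is deterministic and $\delta$ is unrestricted.*
2. *If the players also observe each other's past mixed actions, item 1 still holds, and a $2\eta^2$-equilibrium can be found in polynomial time.*
3. *In the standard model, an $O(\eta^{3/2}\log^{9/2}(2/\eta))$-equilibrium can be found in time polynomial in $L$.*

The three items are proved in Subsections 4.1, 4.2 and 4.3, respectively.

### 4.1 Hardness below $\eta^2$

An approximate equilibrium may behave badly in any single round, so we need a game that can be analyzed on average.

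Let $(A,B)$ be $n\times n$ with entries in $[-1,0]$, and let $\kappa\in(0,1)$. In the *subsidy game*, an action consists of a sign $\pm1$ and a choice in $\{0,1,\dots,n\}$, where $0$ means staying idle. For a mixed action of player 1, let $x\in\mathbb R^n$ list the probabilities of the choices $1,\dots,n$, let $|x|$ be their sum, and let $s$ be the mean sign. Define $y$ and $s'$ likewise for player 2. The payoffs, which lie in $[-3,3]$, are
$$u_1=x^TAy+s'|x|-s(|y|-\kappa),\qquad u_2=x^TBy+s|y|-s'(|x|-\kappa).$$

Put $\alpha=\max_i(Ay)_i$ and $\beta=\max_j(x^TB)_j$, and write $z_+=\max(z,0)$. The best-response payoffs are
$$b_1=(\alpha+s')_++\big||y|-\kappa\big|,\qquad b_2=(\beta+s)_++\big||x|-\kappa\big| .$$
Both lie in $[0,2]$. Define
$$\varphi=b_1+b_2,\qquad R=(|x|\alpha-x^TAy)+(|y|\beta-x^TBy)\ge0 .$$
If $|x|,|y|>0$, then $R/(|x||y|)$ is the sum of the two regrets of $(x/|x|,\,y/|y|)$ in $(A,B)$.

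**Lemma 6.** *Every pair of mixed actions satisfies $u_1+u_2\le\kappa\varphi-R$.*

*Proof.* We have
$$u_1+u_2=\kappa(\alpha+s')+\kappa(\beta+s)+(|x|-\kappa)\alpha+(|y|-\kappa)\beta-R .$$
Since $-|y|\le\alpha\le0$,
$$(|x|-\kappa)\alpha\le(\kappa-|x|)_+\,|y|\le\kappa(\kappa-|x|)_++\kappa(|y|-\kappa)_+ .$$
Adding the symmetric bound for $(|y|-\kappa)\beta$ gives the claim. ∎

Given $\gamma\in(0,1]$, choose an integer $T$ of order $\eta^{-1}\log\frac{2}{\gamma\eta}$ with $\eta T\ge2\ln\frac{512}{\gamma\eta^2}$. Set
$$\kappa=\frac1{2T},\qquad \epsilon=\frac{\gamma\kappa^2}{128}.$$
Since $\eta T\ge9$, we have $e^{\eta T/2}\ge(\eta T)^2$, and therefore $\delta^T\le e^{-\eta T}\le\epsilon$.

**Lemma 7.** *Play an $\epsilon$-equilibrium of the repeated subsidy game, and independently select round $t$ with probability $\eta\delta^t$. With probability at least $1/2$, the mixed actions of that round give a $\gamma$-equilibrium $(x/|x|,\,y/|y|)$ of $(A,B)$.*

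*Proof.* Let $\varphi_k$ and $R_k$ be the values of $\varphi$ and $R$ in round $k$, and put
$$\Phi_t=\sum_{k\ge t}\eta\delta^k\,\mathbb E\varphi_k,\qquad \Psi_t=\sum_{k\ge t}\eta\delta^k\,\mathbb ER_k .$$
A player may follow his strategy before round $t$, and from then on play a one-shot best response to the opponent's current mixed action. He then gets $b_i$ in round $t$ and at least $0$ in every later round. Summing the two equilibrium conditions and using Lemma 6 gives
$$\Phi_t-\Phi_{t+1}\le\kappa\Phi_t-\Psi_t+2\epsilon.\tag{1}$$

Sum (1) over $t<T$. Since $\Phi_t\le\Phi_0$ and $\Phi_T\le4\delta^T\le4\epsilon$, we get $\Phi_0-4\epsilon\le\Phi_0/2+2\epsilon T$. Thus $\Phi_0\le12\epsilon T=6\epsilon/\kappa$. Now (1) at $t=0$ gives $\Psi_0\le8\epsilon$.

By Markov's inequality, the selected round has $\varphi\le\kappa/2$ and $R\le32\epsilon$ with probability at least $1-\frac{12}{128}-\frac14>\frac12$. In that case $|x|,|y|\ge\kappa/2$, and the regrets sum to at most $128\epsilon/\kappa^2=\gamma$. ∎

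Take $\gamma=n^{-c}$ and rescale the payoffs to $[0,1]$. The resulting precision is at least $\eta^2/L^{c'}$ for a constant $c'$. The reduction simulates $O(1/\eta)$ rounds and tests each one. If the strategies are automata, it instead tests every pair of states. This proves Theorem 3(1).

### 4.2 Observable mixed actions

The proof of Lemma 7 is unchanged when mixed actions are observable.

For the algorithm, normalize the game. Let $a$ be a best response to $\hat q$ and $a'$ a best response to $\hat p$. The players repeat
$$p=(1-\eta)\hat p+\eta a,\qquad q=(1-\eta)\hat q+\eta a',$$
and they punish any other mixed action forever.

Put $g=b_1(\hat q)$. Since $\hat p$ is safe, $u_1(p,q)\ge\eta(g-\eta)$. Also $b_1(q)\le g+\eta$. A deviation therefore gains at most $\eta b_1(q)-u_1(p,q)\le2\eta^2$, and the same holds for player 2. This proves Theorem 3(2).

### 4.3 An algorithm for the standard model

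When only realized actions are seen, a player can secretly favor the better actions in his support. We offset the resulting gains by switching between two profiles with different payoffs.

Normalize the game and let $\Lambda=\lceil\log_2(1/\eta)\rceil$. Choose a rational $\rho$ with
$$C\eta\Lambda^3\le\rho^2\le2C\eta\Lambda^3,$$
where $C$ is a large constant. Constants hidden in $O(\cdot)$ below do not depend on $C$. We may assume that $\eta$, and hence $\rho$, is smaller than any fixed constant, since otherwise Theorem 3(3) is trivial.

For a pair $\pi=(\pi_1,\pi_2)$ of mixed actions, the *advantage* of action $a$ of player $i$ is
$$\xi_i(a)=u_i(a,\pi_{-i})-u_i(\pi).$$
It has mean zero under $\pi_i$.

**Lemma 8.** *If the hypothesis of Lemma 1 fails, one can compute in polynomial time two pairs $\pi^0,\pi^1$ of mixed actions, with payoff vectors $U^0,U^1$, and numbers $s_1,s_2>0$, such that for each player $i$:*

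- *(a) $U_i^0,U_i^1\ge-O(\rho^3)$;*
- *(b) either $|U_i^1-U_i^0|\ge s_i$ or $s_i=O(\rho^3)$;*
- *(c) at both pairs, $\xi_i/s_i$ has variance $O(\Lambda^2/\rho^2)$. It is at most $O(\Lambda/\rho^2)$ for every action, and at least $-O(\Lambda/\rho^2)$ on the support.*

**Lemma 9.** *If $C$ is large enough, the data of Lemma 8 yield an $O(\rho^3)$-equilibrium.*

Both lemmas are proved in the appendix. Together with Lemma 1, they give Theorem 3(3). We do not know where between $3/2$ and $2$ the critical exponent of the standard model lies.

## Appendix

### A Proof of Lemma 8

**The game is nearly zero-sum.** By the minimax theorem, some convex combination of $u_1$ and $u_2$ is less than $4\eta$ on every action pair. Name the players so that $u_2$ has weight at least $1/2$. Divide by that weight, and raise the weight of $u_1$ to $\eta$ if it is smaller. This gives $\lambda\in[\eta,1]$ such that
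$$W:=9\eta-u_2-\lambda u_1\in[0,3]$$
on every action pair. Since $\hat p$ and $\hat q$ are safe, $W(\hat p,\hat q)\le9\eta$.

**Reference distributions.** Order the actions of player 1 by increasing $u_1(\cdot,\hat q)$. Let $a_+$ be the last action, and let $a_-$ be the first at which the cumulative mass of $\hat p$ reaches $\rho^2$. Move the mass of all earlier actions to $a_-$, and then mix in $a_+$ with weight $\rho^2$. The result $\bar p$ satisfies
$$\|\bar p-\hat p\|_1\le4\rho^2,\qquad \bar p(a_\pm)\ge\rho^2/2,\qquad u_1(\bar p,\hat q)\ge u_1(\hat p,\hat q).$$
Define $\bar q$ symmetrically. Then $W(\bar p,\bar q)=O(\rho^2)$.

Norms and inner products without a subscript are taken in $L^2(\bar p)$ for player 1 and in $L^2(\bar q)$ for player 2. Put
$$G_1(q)=u_1(\cdot,q)-u_1(\bar p,q),\qquad \sigma_1(q)=\|G_1(q)\|+\rho^2 .$$

Suppose $\|q-\hat q\|_1\le2\rho$. Replacing $\hat q$ by $q$ changes the payoff of each action by at most $2\rho$. Hence $u_1(\bar p,q)\ge u_1(\hat p,q)-8\rho^3$, and so
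$$u_1(\bar p,q)\ge-O(\rho^3).\tag{2}$$
Also $|G_1(q)(a_\pm)|\le\sqrt2\,\|G_1(q)\|/\rho$. Since $a_+$ is the last action and $a_-$ is the first in $\operatorname{supp}\bar p$, there is an absolute constant $K_0\ge1$ with
$$u_1(a,q)-u_1(a',q)\le K_0\,\sigma_1(q)/\rho\qquad\text{for all }a\text{ and all }a'\in\operatorname{supp}\bar p.\tag{3}$$
The definitions and bounds for player 2 are symmetric.

**A local equilibrium.** Let $r\le r^*:=\rho/(2K_0)$. An *$r$-tilt* of player 1 is a function $f$ on $\operatorname{supp}\bar p$ with mean zero, $|f|\le1/2$ and $\|f\|\le r$. We identify it with the mixed action $\bar p(1+f)$. Tilts $g$ of player 2 are defined in the same way. Every tilt is within $\ell_1$-distance $2\rho$ of the safe action, so (2) and (3) apply. Moreover,
$$u_1(f,g)=u_1(\bar p,g)+\langle f,G_1(g)\rangle .$$
By (3), $rG_1(g)/\sigma_1(g)$ is an $r$-tilt. Consequently
$$\max_f\langle f,G_1(g)\rangle\ge r\sigma_1(g)-2r\rho^2 .$$

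Consider the zero-sum game on $r$-tilts in which $f$ maximizes and $g$ minimizes
$$F(f,g)=\lambda\langle f,G_1(g)\rangle-\langle g,G_2(\bar p)\rangle .$$
Up to terms independent of $f$, we have $u_1=F/\lambda$. Up to terms independent of $g$, we have $u_2=-F-\mathbb E_{\bar p\times\bar q}[fgW]$. By Cauchy–Schwarz,
$$\big|\mathbb E[fgW]\big|\le r^2\big(3W(\bar p,\bar q)\big)^{1/2}=O(\rho^3).$$

The function $F$ is bi-affine, and each set of tilts is defined by linear constraints and one convex quadratic constraint. So the ellipsoid method finds a $\lambda\rho^3$-approximate saddle point in polynomial time. At this point both players are within $O(\rho^3)$ of their best tilts, and therefore
$$\langle f,G_1(g)\rangle\ge r\sigma_1(g)-O(\rho^3),\qquad \langle g,G_2(f)\rangle\ge r\sigma_2(f)-O(\rho^3).\tag{4}$$

**Choosing the radius.** Let $J=2\Lambda+1$. Compute such a pair $(f_j,g_j)$ for each radius $r_j=(1+j/J)r^*/2$, where $0\le j\le J$. All the values $\sigma_1(g_j)$ and $\sigma_2(f_j)$ lie in $[\eta,1]$. So the running minimum of each of these two sequences drops by more than half at most $\Lambda$ times. Fix $j\ge1$ at which neither does, and write
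$$f=f_j,\quad g=g_j,\quad r=r_j,\quad\sigma_1=\sigma_1(g),\quad\sigma_2=\sigma_2(f).$$
Among the earlier indices we find $r_{j-1}$-tilts $f'$ and $g'$ with $\sigma_1(g')\le2\sigma_1$ and $\sigma_2(f')\le2\sigma_2$.

For $\alpha,\beta\in[0,1/5]$, let
$$\pi(\alpha,\beta)=\big(f+\alpha(f'-f),\;g+\beta(g'-g)\big).$$
By (2), (4) and Cauchy–Schwarz,
$$u_1(\pi(\alpha,\beta))\ge r\sigma_1(1-2\alpha-3\beta)-O(\rho^3)\ge-O(\rho^3).$$
The same bound holds for player 2, so all these pairs satisfy (a).

**Choosing the two pairs.** Let $\Delta_i(\alpha,\beta)=u_i(\pi(0,0))-u_i(\pi(\alpha,\beta))$. By (4),
$$\Delta_1(\tfrac15,0)=\tfrac15\langle f-f',G_1(g)\rangle\ge\tfrac15(r_j-r_{j-1})\sigma_1-O(\rho^3),$$
and symmetrically for $\Delta_2(0,\frac15)$. Hence, for each $i$, either $\sigma_i=O(\Lambda\rho^2)$ or $\sup|\Delta_i|=\Omega(\rho\sigma_i/\Lambda)$.

The functions $\Delta_i$ are bi-affine. The product of two nonzero bi-affine functions has degree at most two in each variable, so it cannot vanish on the whole grid $\{0,\frac1{10},\frac15\}^2$. By compactness, there is an absolute constant $c_0>0$ such that some grid point satisfies $|\Delta_i|\ge c_0\sup|\Delta_i|$ for both $i$. (If one $\Delta_i$ is identically zero, use a corner that maximizes the other in absolute value.)

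Let $\pi^1$ be the pair at this grid point, and let $\pi^0=\pi(0,0)$. Take $s_i$ to be a rational within a factor two of $c_1\rho\sigma_i/\Lambda$, for a small absolute constant $c_1$. Then (b) holds.

At both pairs, $\|G_i\|\le2\sigma_i$ by convexity, and the density of each mixed action relative to its reference distribution is at most $3/2$. So $\xi_i$ has variance at most $6\sigma_i^2$. By (3), $\xi_i\le2K_0\sigma_i/\rho$ for every action, and $\xi_i\ge-2K_0\sigma_i/\rho$ on the support. Dividing by $s_i$ gives (c). ∎

### B Proof of Lemma 9

**The strategies.** Put $D_i=U_i^1-U_i^0$, and call player $i$ *active* if $|D_i|\ge s_i$. The players maintain a number $\theta_t$, starting from $\theta_0=1/2$. In round $t$ they play $\pi^{k_t}$, where $k_t=1$ if $\theta_t\ge1/2$ and $k_t=0$ otherwise. With $\xi_i^t$ the advantage of the action that player $i$ actually took, they update
$$\delta\theta_{t+1}=\theta_t-\eta k_t-\nu_t,\qquad \nu_t=\eta\sum_{i\text{ active}}\xi_i^t/D_i .$$

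Player $i$ *fails* in round $t$ if $\big|\eta\sum\xi_i\big|>s_i/100$ over some window of at most $\lceil1/\eta\rceil$ consecutive rounds ending at $t$. Let $\tau\le\infty$ be the first round in which someone fails. After round $\tau$, the players use $(p^\circ,q^\circ)$ forever.

By (c), for large $C$, every action has $\eta\xi_i\le s_i/100$, and every prescribed action has $|\eta\xi_i|\le s_i/100$.

**The state stays in $[1/4,3/4]$ for $t\le\tau$.** Over any $\ell$ consecutive rounds before $\tau$, we have $|\sum\nu_t|\le(1+\eta\ell)/50$. In particular, each step moves $\theta$ by at most $1/20$ while $\theta\in[0,1]$.

Suppose that $\theta$ first leaves $[1/4,3/4]$ upwards, after $\ell$ consecutive rounds with $k_t=1$, where $\ell$ is maximal. This run starts at a value of at most $0.55$, and $\theta\le0.8$ throughout it. Since $\theta_{t+1}-\theta_t=\eta(\theta_{t+1}-k_t)-\nu_t$, the run ends at a value of at most
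$$0.55-\eta\ell/5+(1+\eta\ell)/50<3/4 ,$$
a contradiction. A downward exit is excluded in the same way.

**An identity for the utility.** Let $V(\theta)=U_1^0+\theta D_1$. By (a), $V\ge-O(\rho^3)$ on $[0,1]$. Suppose that player 2 follows his strategy and player 1 plays arbitrarily. Then $\xi_2^t$ has conditional mean zero. So for $t\le\tau$, given the history and the current action of player 1,
$$\mathbb E\big[\eta u_1(a^t)+\delta V(\theta_{t+1})\big]=V(\theta_t)+\chi\,\eta\xi_1^t ,$$
where $\chi=0$ if player 1 is active and $\chi=1$ otherwise. Let $w$ be his continuation utility after round $\tau$. Telescoping shows that his total utility is
$$V(\tfrac12)+\chi\,\mathbb E\sum_{t\le\tau}\eta\delta^t\xi_1^t+\mathbb E\big[\delta^{\tau+1}(w-V(\theta_{\tau+1}))\big].\tag{5}$$

**Deviations.** We bound the last two terms of (5) for every strategy of player 1.

If $\chi=1$, then $s_1=O(\rho^3)$ by (b). Split the rounds before $\tau$ into blocks of length $\lceil1/\eta\rceil$. By summation by parts, a block starting at round $t$ contributes at most $\delta^ts_1/100$ to the middle term. Round $\tau$ contributes at most $s_1/100$. So the middle term is $O(\rho^3)$.

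In the last term, $w\le0$ because player 2 is punishing. If the advantage of player 1 in round $\tau$ were omitted from the update, $\theta_{\tau+1}$ would lie in $[0.2,0.8]$. That advantage enters only if he is active, and then it lowers $V(\theta_{\tau+1})$ by at most $s_1/50\le|D_1|/50$. Thus $V(\theta_{\tau+1})\ge\min(U_1^0,U_1^1)\ge-O(\rho^3)$.

Hence no strategy earns more than $V(\frac12)+O(\rho^3)$.

**Compliance.** If both players follow their strategies, the middle term of (5) vanishes and $\theta_{\tau+1}\in[0,1]$. So the utility of player 1 is at least $V(\frac12)-2\,\mathbb E\delta^\tau$.

We use Freedman's inequality [7]. If martingale differences are bounded in absolute value by $b$, and their conditional variances sum to at most $v$, then their sum exceeds $z$ in absolute value with probability at most $2\exp(-z^2/(2v+2bz))$.

Apply it to $\eta\xi_i^t/s_i$ on one window, setting the terms after round $\tau$ to zero. By (c), both $b$ and $v$ are $O(1/(C\Lambda))$. For large $C$, a given window therefore causes a given player to fail with probability at most $\eta^5$. At most $2/\eta$ windows end in each round, so
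$$\mathbb E\delta^\tau\le\sum_t\delta^t\cdot4\eta^4=4\eta^3 .$$

Player 1 thus gains at most $O(\rho^3)$ by deviating, and the argument for player 2 is symmetric. The mixed actions after any history are computable in time polynomial in $L$ and the length of the history. ∎
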